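\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{ex}[definition]{Example}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{thm}[definition]{Theorem}
\newtheorem{cor}[definition]{Corollary}
\newtheorem*{ex*}{Example}
\newtheorem*{conj*}{Conjecture}
\newtheorem*{theorem*}{Theorem}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\ff}{\mathfrak f}
\newcommand{\vX}{\mathfrak X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
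\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\jt}{\langle\tau\rangle}

\begin{document}

\begin{center}
{\Large\bf Weyl laws for singular sub-Riemannian Laplacians}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We prove a Weyl law for every real-analytic sub-Riemannian Laplacian on a closed manifold, with no assumption on its singularities. The number of eigenvalues up to $\lambda$ is $\lambda^\gamma P(\log\lambda)+O(\lambda^{\gamma-\theta})$, where $\gamma$ is rational, $P$ is a non-zero polynomial and $\theta>0$. Moreover the heat trace has a complete asymptotic expansion, the spectral zeta function is meromorphic, and the Weyl measure exists. The same holds for an open and dense set of smooth structures. The proof lifts the heat equation to a path-holonomy bisubmersion of a singular subalgebroid, where it no longer degenerates.
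\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

A sum of squares of bracket-generating vector fields on a closed manifold has discrete spectrum. Its eigenvalue asymptotics have been known since 1976 when the brackets up to each given length span a subbundle. If these ranks jump, the short-time behaviour of the heat kernel is not uniform in the base point, and logarithms and fractional powers appear. Asymptotic formulas are then available only under restrictions on the singularities.

We remove these restrictions for real-analytic vector fields, and for generic smooth ones. The idea comes from Zambon's theory of singular subalgebroids \cite{Za}, which builds on \cite{AS}. There, a finitely generated involutive module of non-constant rank is studied through \emph{bisubmersions}: these are manifolds that map to an ambient Lie groupoid, and to which the module lifts. We solve the heat equation on such a manifold and push the solution forward. The singularities then enter only through the minors of one matrix, and these can be resolved.

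\subsection*{Sub-Riemannian Laplacians}

Let $M$ be a closed connected manifold of dimension $n\ge1$, with a smooth positive density $\mu$. A {\bf H\"ormander system} is a tuple $X=(X_1,\dots,X_k)$ of smooth real vector fields whose iterated brackets of length at most $s$ span $TM$, for some $s$. Its {\bf Laplacian} is
$$L:=\sum_{i=1}^k X_i^*X_i=-\sum_{i=1}^k\big(X_i^2+(\mathrm{div}_\mu X_i)X_i\big).$$
Let $0=\lambda_0<\lambda_1\le\cdots$ be its eigenvalues, with real orthonormal eigenfunctions $\phi_j$. For $\mathrm{Re}\,z>0$ the heat kernel is $p_z(x,y)=\sum_j e^{-z\lambda_j}\phi_j(x)\phi_j(y)$. For real $f\in C^\infty(M)$ put
$$N_f(\lambda):=\sum_{\lambda_j\le\lambda}\int_M f\phi_j^2\,d\mu,\qquad \Theta_f(z):=\int_M f(x)\,p_z(x,x)\,d\mu(x).$$
Thus $N:=N_1$ counts the eigenvalues, and $\Theta_1$ is the heat trace. The two simplest kinds of behaviour are the following.

\begin{ex*}[Equiregular systems]
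Suppose that for each $d$ the brackets of length at most $d$ span a subbundle. Then $N(\lambda)\sim c\lambda^{\gamma}$, where $2\gamma$ is the Hausdorff dimension of the sub-Riemannian distance \cite{Me}.
\end{ex*}

\begin{ex*}[The Grushin torus]
For $X=(\partial_1,\ \sin x_1\,\partial_2)$ on the $2$-torus one has $N(\lambda)\sim c\lambda\log\lambda$, see \cite{MS}, \cite{CHT2}.
\end{ex*}

\subsection*{Main results}

Our main result is proved in Thm.~\ref{thm:weyl}. The density $\mu$ is never required to be analytic.

\begin{thmx}\label{thmx:a}
Assume that $M$ and $X$ are real-analytic. There are a rational number $\gamma\ge n/2$, an integer $0\le\kappa\le n$ and $\theta>0$ such that, as $\lambda\to\infty$:
\begin{itemize}
\item[1)] $N(\lambda)=\lambda^\gamma P(\log\lambda)+O(\lambda^{\gamma-\theta})$, where $P$ is a polynomial of degree $\kappa$ with positive leading coefficient;
\item[2)] $N_f(\lambda)=\lambda^\gamma P_f(\log\lambda)+O(\lambda^{\gamma-\theta})$ for every $f\in C^\infty(M)$, where $P_f$ is a polynomial of degree at most $\kappa$;
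\item[3)] the measures $N(\lambda)^{-1}\sum_{\lambda_j\le\lambda}\phi_j^2\,\mu$ converge weakly to a probability measure, the {\bf Weyl measure}.
\end{itemize}
\end{thmx}

The exponents $\gamma$ and $\kappa$ can be read off from the brackets of $X$, see \eqref{eq:exponents}. We do not compute $\theta$. The power saving comes from an expansion of the heat trace that remains valid close to the imaginary axis (Thm.~\ref{thm:trace}).

\begin{thmx}\label{thmx:b}
Under the same hypotheses there are an integer $q\ge1$ and real numbers $c_{\nu,l}(f)$ with the following property. For every $R\in\R$ there is $D$ such that, for every $f\in C^\infty(M)$,
\begin{equation*}
\Theta_f(z)=\sum_{\substack{\nu\in\frac1q\Z\\ -\gamma\le\nu\le R}}\ \sum_{l=0}^n c_{\nu,l}(f)\,z^\nu(\log z)^l+O\big(t^R(1+|\tau|)^D\big)
\end{equation*}
uniformly for $z=t(1+\ii\tau)$ with $0<t\le1$ and $\tau\in\R$. The function $\zeta\mapsto\sum_{j\ge1}\lambda_j^{-\zeta}$ extends meromorphically to $\mathbb C$, with rational poles of order at most $n+1$.
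\end{thmx}

Both theorems fail for some smooth systems (Ex.~\ref{ex:flat}), but such systems are exceptional.

\begin{thmx}\label{thmx:c}
Fix $M$ and $k$. The conclusions of Theorems \ref{thmx:a} and \ref{thmx:b} hold on an open and dense subset, for the $C^\infty$ topology, of the space of smooth H\"ormander systems $(X_1,\dots,X_k)$.
\end{thmx}

All three theorems are deduced from a description of $p_z(x,x)$ that holds for \emph{every} smooth system and is uniform in $x$ (Thm.~\ref{thm:diag}). Its first term reads
$$p_{\e^2}(x,x)=\frac{1+O(\e)}{\Lambda(x,\e)}\int_{\h(x,\e)}h_1 .$$
Here $h_1$ is the heat kernel of a free nilpotent group, while $\h(x,\e)$ and $\Lambda(x,\e)$ are the kernel and the Jacobian of an explicit linear map.

\subsection*{The Weyl laws of Colin de Verdi\`ere-Hillairet-Tr\'elat}

For arbitrary systems, Fefferman-Phong \cite{FP} found the order of magnitude of $N(\lambda)$ in terms of volumes of sub-Riemannian balls. Chen-Chen-Li \cite{CCL} used resolution of singularities to evaluate the order of magnitude for dilation-homogeneous systems. At a fixed point $x$ the function $p_t(x,x)$ has a complete expansion \cite{BA}, \cite{CHT1}. Near a singular point this expansion is not uniform, so it cannot be integrated over $M$.

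The work closest to ours is that of Colin de Verdi\`ere, Hillairet and Tr\'elat \cite{CHT2}. They obtain heat trace asymptotics and the Weyl measure under two assumptions. The singular set must be stratified by equisingular submanifolds, and the structure must be \emph{nilpotentizable}, that is, locally diffeomorphic to its nilpotent approximation at singular points. They also compute examples that are not nilpotentizable. We take from their work the following expectation for the general analytic case.

\begin{conj*}
For every real-analytic H\"ormander system, $N(\lambda)\sim c\lambda^\gamma(\log\lambda)^\kappa$ with $c>0$, $\gamma$ rational and $\kappa$ a non-negative integer.
\end{conj*}

Theorem \ref{thmx:a} proves this, and adds the lower logarithmic terms and a power saving. To our knowledge, neither the conjecture nor these refinements were known in this generality.

\subsection*{Bisubmersions and hypoelliptic operators}

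Several ingredients of the proof are due to others. We list them, together with what is added here.
\begin{itemize}
\item The module of \S\ref{sec:sub} and its bisubmersions were applied to hypoelliptic operators by Androulidakis-Mohsen-Yuncken \cite{AMY}. The limits of the subspaces $\h(x,\e)$ in the Grassmannian play a central role there and in Mohsen's work \cite{Mo1}; see also \cite{Mo2}. Lemma \ref{lem:lift} is the lifting theorem of Rothschild-Stein \cite{RS}, with a proof in the manner of Goodman \cite{Go}.
\item The preimage of the identities in the bisubmersion is fibrewise \emph{linear}. This follows from the lower bound on periods \cite{Yo}, which Debord \cite{De} applied to bisubmersions. We turn it into an exact formula (Prop.~\ref{prop:units}). It shows that, to all orders, the heat kernel depends \emph{smoothly} on the point $\h(x,\e)$ of the Grassmannian. This is what replaces nilpotentizability.
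\item The transport equations of \S\ref{sec:heat} are of the type used in \cite{BGS}. We solve them in complex time with polynomial bounds, using a theorem of Hulanicki \cite{Hu}. The method of Appendix \ref{app:mellin} goes back to Atiyah \cite{At} and Jeanquartier \cite{Je}.
\end{itemize}

\noindent{\bf Conventions:} We write $\jt:=1+|\tau|$. The letter $C$ denotes constants that may change from line to line and never depend on $x$, $t$, $\e$ or $\tau$. The notation $A\asymp B$ means $C^{-1}B\le A\le CB$. A \emph{unit} is a nowhere vanishing smooth function.

\section{The singular subalgebroid of a H\"ormander system}\label{sec:sub}

In this section and the next, $X$ is any smooth H\"ormander system whose brackets of length at most $s$ span $TM$. We attach a singular subalgebroid to $X$, lift $L$ to a bisubmersion, and compute push-forwards along the identities.

\subsection{Definition of the singular subalgebroid}

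Let $\ff=\bigoplus_{d\ge1}\ff_d$ be the free Lie algebra on $e_1,\dots,e_k$, and let $\natural\colon\ff\to\vX(M)$ be the Lie algebra morphism with $\natural e_i=X_i$. Let $\delta_\e$ act on $\ff_d$ as multiplication by $\e^d$. Put
$$\g:=\ff_1\oplus\dots\oplus\ff_s .$$
This is a subspace of $\ff$. Identified with $\ff/\bigoplus_{d>s}\ff_d$, it is also a nilpotent Lie algebra, hence a group under the Baker-Campbell-Hausdorff product.

Extend $e_1,\dots,e_k$ to a basis $e_1,\dots,e_m$ of $\g$ with $e_j\in\ff_{w_j}$, and declare it orthonormal. Write $X_j:=\natural e_j$ and $Q:=\sum_jw_j$. The Lebesgue measure $du$ is a Haar measure on $\g$.

Consider the Lie groupoid $M\times M\times\R\rightrightarrows M\times\R$, a family of pair groupoids with parameter $\e$. Its Lie algebroid is $TM\times\R$. Let
$$\cB:=\mathrm{Span}_{C_c^\infty(M\times\R)}\{\e^{w_1}X_1,\dots,\e^{w_m}X_m\}.$$
This module is involutive. Indeed, if $w_i+w_j\le s$ then $[X_i,X_j]$ is a constant combination of the $X_l$ with $w_l=w_i+w_j$. Otherwise it is a $C^\infty(M)$-combination of $X_1,\dots,X_m$, and all $w_l$ are smaller than $w_i+w_j$. So $\cB$ is a singular subalgebroid in the sense of \cite{Za}.

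Let $\natural_x\colon\g\to T_xM$ be the surjection $u\mapsto(\natural u)(x)$. The values of the generators of $\cB$ at $(x,\e)$ are the columns of $\natural_x\delta_\e$. Let $\Gr$ be the Grassmannian of subspaces of codimension $n$ in $\g$.

\begin{definition}\label{def:Lambda}
In a chart of $M$, let $\Delta_I(x,\e)$ be the $n\times n$ minors of $\natural_x\delta_\e$. For $\e\ne0$ put
$$\h(x,\e):=\ker(\natural_x\delta_\e)\in\Gr,\qquad \Lambda(x,\e):=\mu(\partial_1,\dots,\partial_n)\Big(\sum_I\Delta_I(x,\e)^2\Big)^{1/2}.$$
\end{definition}

A change of chart multiplies all the $\Delta_I$ by the same unit and leaves $\Lambda$ unchanged. By the Cauchy-Binet formula, $\Lambda(x,\e)$ is the Jacobian of $\natural_x\delta_\e$ in the sense of the coarea formula. Since $1\le w_j\le s$,
\begin{equation}\label{eq:Lbounds}
C^{-1}\e^{ns}\le\Lambda(x,\e)\le C\e^n\qquad(0<\e\le1).
\end{equation}

\subsection{The path-holonomy bisubmersion}

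Write $\Phi^Z_t$ for the flow of a vector field $Z$. For $x\in M$ define
$$\varphi_x\colon\g\to M,\qquad\varphi_x(u):=\Phi_1^{\natural u}(x).$$
By variation of constants, with $Z=\natural u$,
\begin{equation}\label{eq:var}
d_u\varphi_x(v)=\int_0^1\big((\Phi^Z_t)_*\natural v\big)(\varphi_x(u))\,dt .
\end{equation}
In particular $d_0\varphi_x=\natural_x$. Hence there is an open ball $\Omega\subset\g$ around $0$ on which all the $\varphi_x$ are submersions. We shrink $\Omega$ when needed. The path-holonomy bisubmersion \cite[\S2.4]{Za} defined by our generators of $\cB$ is
$$\varphi\colon U:=\{(u,x,\e):\delta_\e u\in\Omega\}\to M\times M\times\R,\qquad(u,x,\e)\mapsto(\varphi_x(\delta_\e u),x,\e).$$
The rank of $\varphi$ drops at $\e=0$. Nevertheless, as for every bisubmersion, the elements of $\cB$ lift along $\varphi$. We need to know the lifts at $\e=0$, so we construct them directly.

For a multi-index $\alpha$ put $[\alpha]:=\sum_jw_j\alpha_j$. Put also $\|u\|:=\max_j|u_j|^{1/w_j}$, so that $\|\delta_\e u\|=\e\|u\|$ for $\e>0$, and $|u|\le C\|u\|$ on $\Omega$.

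\begin{definition}
The {\bf weight} of $u^\beta\partial^\alpha$ is $[\beta]-[\alpha]$. Consider a differential operator $\sum r_\alpha(x,u)\partial_u^\alpha$ with coefficients in $C^\infty(M\times\Omega)$. It has {\bf weight $\ge w$} if, for all $x$, its Taylor series at $u=0$ contains only terms of weight at least $w$.
\end{definition}

Lower bounds on weights add up under composition, and they are preserved by transposition with respect to $du$. For $i\le k$ let $Y_i$ be the left-invariant vector field on the group $\g$ with $Y_i(0)=e_i$. It is divergence-free and polynomial, and all its terms have weight $-1$.

\begin{lemma}\label{lem:lift}
For $i\le k$ there is a vector field $\widetilde X_i$ on $\Omega$, depending smoothly on $x$, which is $\varphi_x$-related to $X_i$ and such that $\widetilde X_i-Y_i$ has weight $\ge0$.
\end{lemma}

\begin{proof}
Let $\psi(T):=\sum_{j<s}(-T)^j/(j+1)!$. We have $\frac{d}{dt}(\Phi_t^Z)_*V=-(\Phi^Z_t)_*[Z,V]$. So Taylor's formula in $t$ turns \eqref{eq:var} into
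\begin{equation}\label{eq:var2}
d_u\varphi_x(v)=\natural\big(\psi(\ad_u)v\big)(\varphi_x(u))+O(|u|^s|v|),
\end{equation}
where $\ad_u$ is taken in $\ff$.

The formula for the differential of the exponential map gives $\psi(\ad_u)Y_i(u)=e_i$ in the nilpotent Lie algebra $\g$. In $\ff$ we therefore have a finite sum
$$\psi(\ad_u)Y_i(u)=e_i+\sum_{d>s}r_d(u),$$
with polynomial maps $r_d\colon\g\to\ff_d$. From $Y_i(\delta_\e u)=\e^{-1}\delta_\e Y_i(u)$ we get $r_d(\delta_\e u)=\e^{d-1}r_d(u)$. Hence $r_d(u)=O(\|u\|^s)$ on $\Omega$, and \eqref{eq:var2} yields
$$E_i(x,u):=d_u\varphi_x(Y_i(u))-X_i(\varphi_x(u))=O(\|u\|^s).$$
Choose a right inverse $\sigma(x,u)$ of $d_u\varphi_x$, smooth in $(x,u)$, and set $\widetilde X_i:=Y_i-\sigma E_i$. This field is $\varphi_x$-related to $X_i$. The coefficients of $\sigma E_i$ are smooth and $O(\|u\|^s)$, so their Taylor series involve only monomials $u^\beta$ with $[\beta]\ge s$. Each $\partial/\partial u_j$ has weight $\ge-s$, and the lemma follows.
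\end{proof}

\begin{remark}
The vector field $\e\,\delta_\e^*\widetilde X_i$ on $U$ lifts $\e X_i$. By the lemma it extends smoothly to $\e=0$, where it equals $Y_i$. So the lifted system is bracket-generating on the fibres over $\e=0$, and it is the same on all of them, whatever the singularities of $X$.
\end{remark}

For $g\in C_c^\infty(\Omega)$ define $\varphi_{x!}g\in C^\infty(M)$ by $(\varphi_x)_*(g\,du)=(\varphi_{x!}g)\,\mu$. This is fibre integration for the submersion $(x,u)\mapsto(x,\varphi_x(u))$. Thus, for $g$ supported in a fixed compact subset of $\Omega$,
\begin{equation}\label{eq:push}
\|\varphi_{x!}g\|_{C^r}\le C_r\|g\|_{C^r}\quad\text{uniformly in }x .
\end{equation}

\begin{prop}\label{prop:inter}
There is a second order differential operator $\cL$ on $\Omega$, depending smoothly on $x$, such that
\begin{itemize}
\item[a)] $L\,\varphi_{x!}g=\varphi_{x!}\cL g$ for all $g\in C_c^\infty(\Omega)$,
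\item[b)] $\cL-\cL_0$ has weight $\ge-1$, where $\cL_0:=-\sum_{i\le k}Y_i^2$.
\end{itemize}
\end{prop}

\begin{proof}
The operator $\widetilde L:=-\sum_i\big(\widetilde X_i^2+((\mathrm{div}_\mu X_i)\circ\varphi_x)\widetilde X_i\big)$ satisfies $\widetilde L(f\circ\varphi_x)=(Lf)\circ\varphi_x$. Let $\cL$ be its transpose. Since $L$ is symmetric, for all $f\in C^\infty(M)$ we have
$$\int_Mf\,L\varphi_{x!}g\,d\mu=\int_\Omega\widetilde L(f\circ\varphi_x)\,g\,du=\int_Mf\,\varphi_{x!}\cL g\,d\mu .$$
This is a). Item b) follows from Lemma \ref{lem:lift}, because $\cL_0$ is its own transpose.
\end{proof}

For $l\ge1$ let $\cL_l$ be the part of weight $l-2$ of the Taylor series of $\cL$. It is a finite sum of terms $c(x)u^\beta\partial^\alpha$ with $c\in C^\infty(M)$. For every $K\ge1$, the operator $\cL-\sum_{l<K}\cL_l$ has weight $\ge K-2$.

\subsection{Restriction to the identities}

For a function $a$ on $\g$ and $\e>0$ put $D_\e a:=\e^{-Q}\,a\circ\delta_\e^{-1}$. Integrals over subspaces of $\g$ refer to their Euclidean measure.

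\begin{prop}\label{prop:units}
If $\Omega$ is small enough, there is $J\in C^\infty(M\times\Omega)$ with $J(x,0)=1$ such that
\begin{equation}\label{eq:units}
\big(\varphi_{x!}(\chi D_\e a)\big)(x)=\frac1{\Lambda(x,\e)}\int_{\h(x,\e)}\chi(\delta_\e v)\,J(x,\delta_\e v)\,a(v)\,dv
\end{equation}
for all $\chi\in C_c^\infty(\Omega)$, $a\in C^\infty(\g)$, $x\in M$ and $\e>0$.
\end{prop}

\begin{proof}
\underline{Claim:} \emph{For $u\in\Omega$ we have $\varphi_x(u)=x$ if and only if $\natural_xu=0$.}

Put $Z=\natural u$ and $c(t)=\Phi_t^Z(x)$. Since $M$ is compact, we can take $\Omega$ so small that $c([0,1])$ always lies in a chart in which the derivative $Z'$ has norm at most $1/2$. From $\ddot c=Z'(c)\dot c$ we get $|\dot c(t)-Z(x)|\le(e^{1/2}-1)|Z(x)|$ on $[0,1]$. Hence $|c(1)-x|\ge(2-e^{1/2})|Z(x)|$. This proves one implication, and the other is clear. \hfill$\bigtriangleup$

Fix a connection $\nabla$ on $TM$, and put
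$$S(x,u):=\int_0^1\exp\big(t\,(\nabla Z)_x\big)\,dt\ \in\mathrm{End}(T_xM),\qquad Z=\natural u .$$
We have $S(x,0)=\mathrm{Id}$, so $J:=1/\det S$ is smooth and positive for small $\Omega$. If $Z(x)=0$, then $(\nabla Z)_x$ is the linearization of $Z$ at $x$, and \eqref{eq:var} gives $d_u\varphi_x=S(x,u)\circ\natural_x$.

Thus the fibre of $\varphi_x|_\Omega$ over $x$ equals the fibre of $\natural_x|_\Omega$ over $0$. Along it, the Jacobians of the two maps differ by the factor $\det S$. By the coarea formula, $(\varphi_{x!}g)(x)$ is therefore the density at $0\in T_xM$, with respect to $\mu_x$, of $(\natural_x)_*(Jg\,du)$.

For $g=\chi D_\e a$, the measure $Jg\,du$ is the image under $\delta_\e$ of $\chi(\delta_\e v)J(x,\delta_\e v)a(v)\,dv$. The coarea formula for the linear map $\natural_x\delta_\e$ now gives \eqref{eq:units}.
\end{proof}

\section{The heat kernel}\label{sec:heat}

We solve the heat equation on the bisubmersion to any order, and then apply Prop.~\ref{prop:units}. In this section $z:=1+\ii\tau$ with $\tau\in\R$, and the time is $tz$ with $0<t\le1$. We fix $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $0$.

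\subsection{The transport equations}

Let $\cS(\g)$ be the Schwartz space and $*$ the convolution of the group $\g$. We use the following result on the self-adjoint operator $\cL_0\ge0$.

\begin{theorem*}[Hulanicki \cite{Hu}]
For $F\in\cS(\R)$ there is $k_F\in\cS(\g)$ such that $F(\cL_0)g=g*k_F$ for all $g\in L^2(\g)$.
\end{theorem*}

The map $F\mapsto k_F$ is continuous, by the closed graph theorem. Call a family in $\cS(\g)$ indexed by $\tau$ {\bf tempered} if each of its Schwartz seminorms is bounded by some $C\jt^C$. Take $F(\lambda)=e^{-z\lambda}$, multiplied by a fixed smooth function which is $1$ on $[0,\infty)$ and $0$ on $(-\infty,-1]$. We see that the convolution kernels $h_z$ of $e^{-z\cL_0}$ form a tempered family.

The maps $D_\e$ respect convolution, and $\cL_lD_\e=\e^{l-2}D_\e\cL_l$. In particular
\begin{equation}\label{eq:semigroup}
e^{-tz\cL_0}g=g*D_{\sqrt t}\,h_z .
\end{equation}
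Letting $t\to0$ shows that $\int h_z=1$. Let $\cT$ be the space of finite $C^\infty(M)$-linear combinations of tempered families. It is stable under the $\cL_l$ and under multiplication by $z$.

\begin{lemma}\label{lem:transport}
There are $a_0,a_1,\ldots\in\cT$, with $a_0=h_z$, such that the functions $g_j(t):=t^{j/2}D_{\sqrt t}\,a_j$ satisfy
\begin{equation}\label{eq:transport}
\partial_tg_j+z\sum_{l=0}^j\cL_l\,g_{j-l}=0\qquad(t>0).
\end{equation}
\end{lemma}

\begin{proof}
For $j=0$ this follows from \eqref{eq:semigroup}. Let $j\ge1$, and put $b:=-z\sum_{l=1}^j\cL_la_{j-l}\in\cT$. By homogeneity, \eqref{eq:transport} reads
\begin{equation}\label{eq:inhom}
(\partial_t+z\cL_0)g_j=t^{j/2-1}D_{\sqrt t}\,b .
\end{equation}
Define
\begin{equation}\label{eq:aj}
a_j:=\int_0^1\sigma^{j/2-1}\,(D_{\sqrt\sigma}\,b)*(D_{\sqrt{1-\sigma}}\,h_z)\,d\sigma .
\end{equation}

\underline{Claim:} \emph{The integral converges in $\cS(\g)$, and $a_j\in\cT$.}

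By linearity we may assume that $b$ is a tempered family. The group law is polynomial. So for each Schwartz seminorm $\mathsf p$ there are a seminorm $\mathsf p'$ and an integer $r$ with
$$\mathsf p(g*g')+\mathsf p(g'*g)\le\big\|(1+|u|)^rg\big\|_{L^1}\ \mathsf p'(g').$$
For $\e\le1$ the map $D_\e$ does not increase the weighted $L^1$ norm. For $2^{-1/2}\le\e\le1$ the maps $D_\e$ are equicontinuous on $\cS(\g)$. One of $\sigma$ and $1-\sigma$ is at least $1/2$, and we let the corresponding factor play the role of $g'$. It follows that $\mathsf p$ of the convolution in \eqref{eq:aj} is at most $C\jt^C$, uniformly in $\sigma\in(0,1)$. Finally, $\sigma^{j/2-1}$ is integrable. \hfill$\bigtriangleup$

By \eqref{eq:semigroup} and a change of variable,
$$g_j(t)=\int_0^te^{-(t-\sigma)z\cL_0}\big(\sigma^{j/2-1}D_{\sqrt\sigma}\,b\big)\,d\sigma .$$
For $0<t_0<t$, the part of the integral over $(0,t_0)$ equals $e^{-(t-t_0)z\cL_0}g_j(t_0)$. On $[t_0,t]$ the source term is smooth with values in $\cS(\g)$. So Duhamel's principle gives \eqref{eq:inhom}.
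\end{proof}

\subsection{Construction of the parametrix}

\begin{lemma}\label{lem:weight}
Let $\mathcal R$ be a differential operator of weight $\ge w$ whose coefficients have compact support in $M\times\Omega$. For each $r$ there is a Schwartz seminorm $\mathsf p$ such that
$$\|\mathcal RD_\e a\|_{C^r}\le\e^{w-Q-sr}\,\mathsf p(a)\qquad(a\in\cS(\g),\ 0<\e\le1,\ x\in M).$$
\end{lemma}

\begin{proof}
The operator $\partial^\beta\circ\mathcal R$ has weight $\ge w-s|\beta|$, so it is enough to treat $r=0$. Let $r_\alpha\partial^\alpha$ be a term of $\mathcal R$, and let $d:=\max(w+[\alpha],0)$. Taylor's formula gives $|r_\alpha(x,u)|\le C\|u\|^d$. At $u=\delta_\e v$ we get
$$|r_\alpha\,\partial^\alpha D_\e a|\le C\e^{d-[\alpha]-Q}\,\|v\|^d\,|\partial^\alpha a(v)|,$$
and $d-[\alpha]\ge w$.
\end{proof}

Iterating H\"ormander's subelliptic estimates \cite{Ho} and using the Sobolev embedding, we find an integer $r_0$ such that
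\begin{equation}\label{eq:subell}
\|f\|_{C^0}\le C\|(1+L)^{r_0}f\|_{L^2}
\end{equation}
on the domain of $(1+L)^{r_0}$. Put $K_0:=Q+2sr_0$.

\begin{prop}\label{prop:param}
For $K>K_0$ let $E(t):=\varphi_{x!}\big(\chi\sum_{j<K}g_j(t)\big)$. Then
$$\|p_{tz}(x,\cdot)-E(t)\|_{C^0}\le C\jt^C\,t^{(K-K_0)/2}\qquad(0<t\le1).$$
\end{prop}

\begin{proof}
By Prop.~\ref{prop:inter} and \eqref{eq:transport} we have $(\partial_t+zL)E=\varphi_{x!}\rho$, where
$$\rho(t)=z\sum_{j<K}\mathcal R_j\,g_j(t),\qquad\mathcal R_j:=\cL\circ\chi-\chi\sum_{l<K-j}\cL_l .$$
The operator $\mathcal R_j$ has compactly supported coefficients and weight $\ge K-j-2$. Lemma \ref{lem:weight} with $\e=\sqrt t$, together with \eqref{eq:push}, gives
\begin{equation}\label{eq:rho}
\|(1+L)^{r_0}\varphi_{x!}\rho(t)\|_{L^2}\le C\|\rho(t)\|_{C^{2r_0}}\le C\jt^C\,t^{(K-K_0)/2-1}.
\end{equation}
For $f\in C^\infty(M)$, as $t\to0$,
$$\int_MfE(t)\,d\mu=\sum_{j<K}t^{j/2}\int_\g\big(\chi\cdot(f\circ\varphi_x)\big)(\delta_{\sqrt t}v)\,a_j(v)\,dv\ \longrightarrow\ f(x)\int_\g h_z=f(x).$$
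Take for $f$ the eigenfunctions of $L$, and solve the resulting scalar differential equations. We obtain
$$E(t)-p_{tz}(x,\cdot)=\int_0^te^{-(t-\sigma)zL}\,\varphi_{x!}\rho(\sigma)\,d\sigma .$$
The operators $e^{-(t-\sigma)zL}$ are contractions of $L^2$ and commute with $L$. So \eqref{eq:subell} and \eqref{eq:rho} give the estimate.
\end{proof}

\subsection{The heat kernel on the diagonal}

\begin{thm}\label{thm:diag}
Let $X$ be a smooth H\"ormander system and $R\in\R$. There are smooth functions $A^\tau$ on $M\times[-1,1]\times\Gr$, for $\tau\in\R$, such that:
\begin{itemize}
\item[a)] for every $r$ there is $C$ with $\|A^\tau\|_{C^r}\le C\jt^C$,
\item[b)] $A^\tau(x,0,\h)=\int_\h h_{1+\ii\tau}$,
\item[c)] for all $x\in M$, $0<\e\le1$ and $\tau\in\R$,
$$\Big|\,p_{\e^2(1+\ii\tau)}(x,x)-\frac{A^\tau(x,\e,\h(x,\e))}{\Lambda(x,\e)}\Big|\le C\jt^C\e^R .$$
\end{itemize}
\end{thm}

\begin{proof}
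Take $K>K_0+|R|$ and define
$$A^\tau(x,\e,\h):=\sum_{j<K}\e^j\int_\h\chi(\delta_\e v)\,J(x,\delta_\e v)\,a_j(v)\,dv .$$
Item b) is immediate, and c) follows from Propositions \ref{prop:units} and \ref{prop:param}.

For a), choose locally on $\Gr$ a smooth family of linear isometries $\iota_\h\colon\R^{m-n}\to\h$, and substitute $v=\iota_\h v'$. The derivatives in $(x,\e,\h)$ of $(\chi J)(x,\delta_\e\iota_\h v')$ grow at most polynomially in $v'$. Those of $a_j(\iota_\h v')$ decay rapidly in $v'$, with bounds polynomial in $\tau$, because $a_j\in\cT$. So we may differentiate under the integral sign.
\end{proof}

\begin{cor}\label{cor:first}
The function $H(\h):=\int_\h h_1$ is smooth and positive on $\Gr$. As $\e\to0$, uniformly in $x$,
$$p_{\e^2}(x,x)=\frac{H(\h(x,\e))}{\Lambda(x,\e)}\,(1+O(\e)).$$
\end{cor}

\begin{proof}
The semigroup $e^{-t\cL_0}$ preserves positivity, so $h_1\ge0$. Also $h_1(0)=\|D_{1/\sqrt2}\,h_1\|_{L^2}^2>0$. Hence $H$ has a positive minimum on the compact manifold $\Gr$. Now apply Thm.~\ref{thm:diag} with $\tau=0$ and $R=1$, and use \eqref{eq:Lbounds}.
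\end{proof}

\begin{remark}
This sharpens the estimate $p_{\e^2}(x,x)\asymp1/\Lambda(x,\e)$, which follows from \cite{JS} and \cite{NSW}.
\end{remark}

\section{The Weyl law}\label{sec:weyl}

By Thm.~\ref{thm:diag}, all the non-smoothness of the heat kernel on the diagonal is contained in $\Lambda$ and $\h$. Both are functions of the minors $\Delta_I$. We now resolve these minors and integrate over $M$.

\subsection{Monomializations}

\begin{definition}\label{def:mono}
A {\bf monomialization} of $X$ is a proper smooth map $\pi\colon W\to M\times(-1,1)$, defined on a manifold of dimension $n+1$, with the following properties.
\begin{itemize}
\item[i)] $\pi$ restricts to a diffeomorphism over $\{\e\ne0\}$.
\item[ii)] Every point of $W$ over $\{\e=0\}$ is the centre of coordinates $y=(y_0,\dots,y_n)$ in which, for some $I_0$ and some multi-indices $\mathbf a,\mathbf b$,
$$\e\circ\pi=\text{unit}\cdot y^{\mathbf a},\qquad\Delta_{I_0}\circ\pi=\text{unit}\cdot y^{\mathbf b},$$
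and every $\Delta_I\circ\pi$ is a smooth multiple of $\Delta_{I_0}\circ\pi$.
\end{itemize}
We call $X$ {\bf monomializable} if such a map exists for some admissible $s$.
\end{definition}

Note that $\mathbf a\ne0$. Moreover $\mathbf b_i=0$ whenever $\mathbf a_i=0$, because the minors have no common zero with $\e\neq0$.

We use principalization of ideals in the following form.

\begin{theorem*}[Hironaka \cite{Hi}; see {\cite[Thm.~1.10]{BM}}]
Let $\cI$ be a locally finitely generated sheaf of ideals on a real-analytic manifold, with nowhere dense zero set. Let $O$ be a relatively compact open subset. Then there are an analytic manifold $W$ and a proper analytic map $\pi\colon W\to O$, which is an isomorphism over the complement of the zero set, such that the pull-back of $\cI$ is locally generated by a monomial in suitable analytic coordinates.
\end{theorem*}

\begin{prop}\label{prop:mono}
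The following systems are monomializable:
\begin{itemize}
\item[a)] all real-analytic H\"ormander systems,
\item[b)] the members of an open and dense set of smooth H\"ormander systems.
\end{itemize}
\end{prop}

\begin{proof}
a) In analytic charts the $\Delta_I$ generate a sheaf of ideals $\cI$ on $M\times\R$, whose zero set is $\{\e=0\}$. Apply the theorem to $\e\cI$ and $O=M\times(-1,1)$. Then i) holds.

The analytic local rings of $W$ are factorial, and $\e\circ\pi$ divides the monomial that generates the pull-back of $\e\cI$. So $\e\circ\pi$ is a unit times a monomial, and the pull-back of $\cI$ is generated by a monomial. In a local ring, any finite set of generators of a principal ideal contains a generator. This gives $I_0$, hence ii).

b) This is proved in Appendix \ref{app:generic}.
\end{proof}

Therefore Theorems \ref{thmx:a}, \ref{thmx:b} and \ref{thmx:c} all follow from Theorems \ref{thm:trace} and \ref{thm:weyl} below. Monomializations enter only through the next statement, which is proved in Appendix \ref{app:mellin}.

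\begin{prop}\label{prop:mellin}
Let $X$ be monomializable. There are an integer $q_0\ge1$ and $\nu_0\in\R$ with the following property. For every $R$ there are $r$ and $C$ such that, for every $B\in C^\infty(M\times[-1,1]\times\Gr)$ and all $0<\e\le1$,
$$\Big|\int_M\frac{B(x,\e,\h(x,\e))}{\Lambda(x,\e)}\,d\mu(x)-\sum_{\substack{\nu\in\frac1{q_0}\Z\\ \nu_0\le\nu\le R}}\sum_{l=0}^nb_{\nu,l}\,\e^\nu(\log\e)^l\Big|\le C\|B\|_{C^r}\,\e^R ,$$
where the $b_{\nu,l}$ are constants with $|b_{\nu,l}|\le C\|B\|_{C^r}$.
\end{prop}

\subsection{The heat trace}

\begin{thm}\label{thm:trace}
Let $X$ be monomializable. There are a rational number $\gamma\ge n/2$, an integer $0\le\kappa\le n$ and $c>0$ such that $\Theta_1(t)\sim c\,t^{-\gamma}|\log t|^\kappa$ as $t\to0$. The exponents are determined by
\begin{equation}\label{eq:exponents}
\int_M\frac{d\mu(x)}{\Lambda(x,\e)}\asymp\e^{-2\gamma}|\log\e|^\kappa\qquad(\e\to0).
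\end{equation}
Further, the conclusions of Theorem \ref{thmx:b} hold, and $c_{-\gamma,l}(f)=0$ for $l>\kappa$.
\end{thm}

\begin{proof}
Put $q:=2q_0$ and $t=\e^2$. Apply Thm.~\ref{thm:diag}, and then Prop.~\ref{prop:mellin} with $B=fA^\tau$, both with $2R$ in place of $R$. We obtain
\begin{equation}\label{eq:raw}
\Theta_f(t(1+\ii\tau))=\sum_{\substack{\nu\in\frac1q\Z\\ \nu_0/2\le\nu\le R}}\sum_{l=0}^nc_{\nu,l}(f,\tau)\,t^\nu(\log t)^l+O(t^R\jt^D).
\end{equation}
Here $c_{\nu,l}(f,\tau)=O(\jt^D)$, and $D$ does not depend on $f$. By uniqueness of asymptotic expansions, the coefficients do not depend on $R$. Put $c_{\nu,l}(f):=c_{\nu,l}(f,0)$. These numbers are real, since $\Theta_f(t)$ is real.

\underline{Claim:} \emph{For each $\nu$, the sum over $l$ in \eqref{eq:raw} equals $\sum_lc_{\nu,l}(f)z^\nu(\log z)^l$, where $z=t(1+\ii\tau)$.}

Every $\omega$ with $\mathrm{Re}\,\omega>0$ is a positive multiple of some $1+\ii\tau$. So \eqref{eq:raw} gives an expansion of $\Theta_f(t\omega)$ in the functions $t^\nu(\log t)^l$ as $t\to0$. It is locally uniform in $\omega$ and has locally bounded coefficients.

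Order the terms by decreasing size. Each coefficient is obtained from $\Theta_f(t\omega)$ by subtracting the preceding terms, dividing by $t^\nu(\log t)^l$, and taking a locally uniform limit. By induction, all the coefficients are holomorphic in $\omega$. For $\omega>0$ they are the coefficients of $\sum c_{\nu,l}(f)(t\omega)^\nu(\log t+\log\omega)^l$. By the identity theorem the same holds for all $\omega$. \hfill$\bigtriangleup$

By Cor.~\ref{cor:first} and \eqref{eq:Lbounds}, for small $\e$,
$$\Theta_1(\e^2)\asymp\int_M\frac{d\mu(x)}{\Lambda(x,\e)}\ge C^{-1}\e^{-n}.$$
Hence the expansion of $\Theta_1(t)$ has a first non-zero term $c\,t^{-\gamma}|\log t|^\kappa$. It satisfies $c>0$, $\gamma\ge n/2$ and \eqref{eq:exponents}. Since $|\Theta_f(t)|\le\|f\|_{C^0}\Theta_1(t)$, no larger term occurs for any $f$. This proves the expansion in Theorem \ref{thmx:b}.

Finally, for $\mathrm{Re}\,\zeta>\gamma$,
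$$\sum_{j\ge1}\lambda_j^{-\zeta}=\frac1{\Gamma(\zeta)}\int_0^\infty t^{\zeta-1}(\Theta_1(t)-1)\,dt .$$
The integral over $[1,\infty)$ is entire. On $(0,1]$ we insert the expansion and use $\int_0^1t^{\zeta+\nu-1}(\log t)^l\,dt=(-1)^l\,l!\,(\zeta+\nu)^{-l-1}$. The remainder is holomorphic for $\mathrm{Re}\,\zeta>-R$, and $R$ is arbitrary.
\end{proof}

\subsection{Counting eigenvalues}

\begin{thm}\label{thm:weyl}
If $X$ is monomializable, the conclusions of Theorem \ref{thmx:a} hold, with $\gamma$ and $\kappa$ as in Thm.~\ref{thm:trace}.
\end{thm}

\begin{proof}
By linearity we may assume $f\ge0$. Then $dN_f$ is a positive measure on $[0,\infty)$, with Laplace transform $\Theta_f$.

Differentiate the identity $\int_0^\infty e^{-z\lambda}\,d(\lambda^\gamma)=\Gamma(\gamma+1)z^{-\gamma}$ repeatedly with respect to $\gamma$. This yields a real polynomial $P_f$ of degree at most $\kappa$ such that $G(\lambda):=\lambda^\gamma P_f(\log\lambda)$ satisfies
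$$\int_0^\infty e^{-z\lambda}\,dG(\lambda)=z^{-\gamma}\sum_{l\le\kappa}c_{-\gamma,l}(f)(\log z)^l .$$
For $f=1$ the coefficient of degree $\kappa$ is $c/\Gamma(\gamma+1)>0$. Put $\beta:=1/(2q)$. The expansion in Theorem \ref{thmx:b} with $R=-\gamma+\beta$ gives, for some integer $D$ independent of $f$,
\begin{equation}\label{eq:laplace}
\Big|\int e^{-t(1+\ii\tau)\lambda}\,d(N_f-G)(\lambda)\Big|\le C\,t^{-\gamma+\beta}\jt^D\qquad(0<t\le1).
\end{equation}

For $0<\eta<1$ choose a smooth function $F_\eta\colon\R\to[0,1]$, equal to $1$ on $[0,1]$ and supported in $[-1,1+\eta]$, with $\|F_\eta\|_{C^{D+2}}\le C\eta^{-D-2}$. Fourier inversion applied to $e^\lambda F_\eta(\lambda)$ gives
$$F_\eta(\lambda)=\int_\R e^{-(1+\ii\tau)\lambda}\,\psi_\eta(\tau)\,d\tau,\qquad|\psi_\eta(\tau)|\le C\eta^{-D-2}\jt^{-D-2}.$$
Integrate \eqref{eq:laplace} against $\psi_\eta$. For $t\le1/2$, the total variation of $G$ on $[1/t,(1+\eta)/t]$ is at most $C\eta\,t^{-\gamma}|\log t|^\kappa$. Therefore
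\begin{equation}\label{eq:smoothed}
\int F_\eta(t\lambda)\,dN_f(\lambda)=G(1/t)+O\big(\eta\,t^{-\gamma}|\log t|^\kappa+\eta^{-D-2}\,t^{-\gamma+\beta}\big).
\end{equation}
The left-hand side lies between $N_f(1/t)$ and $N_f((1+\eta)/t)$. Use \eqref{eq:smoothed} with $t=1/\lambda$ for an upper bound, and with $t=(1+\eta)/\lambda$ for a lower bound. For $\lambda\ge4$ we get
$$|N_f(\lambda)-G(\lambda)|\le C\lambda^\gamma\big(\eta(\log\lambda)^\kappa+\eta^{-D-2}\lambda^{-\beta}\big).$$
The choice $\eta=\lambda^{-\beta/(D+3)}$ proves 1) and 2), with any $0<\theta<\beta/(D+3)$.

It follows that $N_f(\lambda)/N(\lambda)$ converges for every smooth $f$. The measures in 3) are probability measures, and $C^\infty(M)$ is dense in $C^0(M)$. So 3) holds.
\end{proof}

\subsection{Examples}

\begin{ex}[Equiregular systems]
Let $X$ be smooth and equiregular. Each minor is $\e^{w(I)}$ times a function of $x$, where $w(I)=\sum_{j\in I}w_j$. Near a given point, choose $I_0$ so that $(X_j)_{j\in I_0}$ is a frame adapted to the flag of bracket subbundles. Then $\Delta_{I_0}$ is a unit times $\e^{w(I_0)}$, and the minors with $w(I)<w(I_0)$ vanish identically. So the identity map is a monomialization. Thm.~\ref{thm:weyl} gives M\'etivier's law with a power saving, where $2\gamma=w(I_0)$ and $\kappa=0$.
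\end{ex}

The next two examples are of the kind considered in \cite{CHT2}. They live on the torus $(\R/2\pi\Z)^n$, with $X=(\partial_1,\dots,\partial_{n-1},g\,\partial_n)$. Let $\alpha$ range over the multi-indices in the first $n-1$ variables. Each $(\partial^\alpha g)\partial_n$ is a bracket of length $|\alpha|+1$. Conversely, by induction, each bracket of length $d\ge2$ is a smooth combination of the $(\partial^\alpha g)\partial_n$ with $|\alpha|<d$. Hence
\begin{equation}\label{eq:torus}
\Lambda(x,\e)\asymp\e^n\sum_{|\alpha|<s}\e^{|\alpha|}\,|\partial^\alpha g(x)| .
\end{equation}

\begin{ex}[Fractional exponents and flat systems]\label{ex:flat}
Let $n=2$, $s=3$ and $g=\sin^2x_1+b(x_2)^2$. Then $\Lambda\asymp\e^2(g+\e^2)$, so
$$\int_M\frac{d\mu}{\Lambda}\asymp\e^{-2}\int\frac{dx_2}{|b(x_2)|+\e}.$$
For $b=\sin^lx_2$ with $l\ge2$, formula \eqref{eq:exponents} gives $\gamma=\frac32-\frac1{2l}$ and $\kappa=0$. So the denominator of $\gamma$ is not bounded in terms of $n$, $k$ and $s$.

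For $b=\exp(-1/|\sin x_2|)$, Cor.~\ref{cor:first} gives $\Theta_1(t)\asymp t^{-3/2}/|\log t|$. So Theorems \ref{thmx:a} and \ref{thmx:b} do not extend to all smooth systems.
\end{ex}

\begin{ex}[The bound $\kappa\le n$ is attained]
Let $n\ge2$, $s=n+1$ and $g=\prod_{i=1}^n\sin\ell_i$, where $\ell_i=x_i$ for $i<n$ and $\ell_n=x_1-x_n$. Multiplying $g$ by a unit changes the sum in \eqref{eq:torus} by a bounded factor. So locally we may replace $g$ by a product of affine functions. The sum is then a norm of the polynomial $v\mapsto g(x+\e v)$ on $\R^{n-1}$. For polynomials of bounded degree, the norm of a product is comparable to the product of the norms. Thus $\Lambda\asymp\e^n\prod_i(|\sin\ell_i|+\e)$. The $\ell_i$ are coordinates on the torus, so \eqref{eq:exponents} gives $\gamma=n/2$ and $\kappa=n$.
\end{ex}

\appendix

\section{Asymptotics of fibre integrals}\label{app:mellin}

We prove Prop.~\ref{prop:mellin} by computing a Mellin transform in the charts of a monomialization $\pi\colon W\to M\times(-1,1)$.

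\begin{proof}[Proof of Prop.~\ref{prop:mellin}]
Consider a chart as in Def.~\ref{def:mono}. Multiplying one coordinate $y_i$ with $\mathbf a_i>0$ by a unit, we arrange that $\e\circ\pi=\pm y^{\mathbf a}$. We shrink the chart to a cube centred at $0$ which lies over a chart of $M$. On this cube:
\begin{itemize}
\item $\Lambda\circ\pi$ is $|y^{\mathbf b}|$ times a positive smooth function.
\item $\h\circ\pi$ extends smoothly across $\{\e=0\}$. Indeed, the Pl\"ucker coordinates of $\h^\perp$ are the smooth functions $(\Delta_I/\Delta_{I_0})\circ\pi$, one of which equals $1$.
\item The Jacobian determinant of $\pi$ has constant sign on each open orthant, by i). So on each orthant its absolute value is the restriction of a smooth function.
\end{itemize}
Since $\pi$ is proper, finitely many such cubes cover $\pi^{-1}\{|\e|\le\e_0\}$ for some $\e_0>0$. Multiply $B$ by a fixed cut-off function of $\e$, equal to $1$ near $0$ and supported in $(-\e_0,\e_0)$. This changes the integral in the statement only for $\e$ bounded away from $0$, and only by $O(\|B\|_{C^0})$.

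Let $T(\e)$ be the modified integral. It is smooth on $(0,\infty)$, vanishes for $\e\ge\e_0$, and is $O(\e^{-ns})$ by \eqref{eq:Lbounds}. For large $\mathrm{Re}\,\zeta$ put
$$\widehat T(\zeta):=\int_0^\infty\e^{\zeta-1}T(\e)\,d\e .$$
This is an integral over $M\times(0,1)$. We pull it back to $W$, use a partition of unity, and split each cube into orthants. After changing signs of coordinates, $\widehat T(\zeta)$ becomes a finite sum of integrals
\begin{equation}\label{eq:orthant}
\int_{(0,\infty)^{n+1}}\ \prod_{i\in\mathcal A}y_i^{\,\omega_i-1}\ \psi(y)\,dy,\qquad\omega_i:=(\zeta-1)\mathbf a_i-\mathbf b_i+1 .
\end{equation}
Here $\mathcal A:=\{i:\mathbf a_i>0\}$ is not empty. The function $\psi$ is smooth on $\R^{n+1}$, has support in a fixed compact set, and satisfies $\|\psi\|_{C^r}\le C_r\|B\|_{C^r}$ for all $r$.

Integrate by parts $d\ge2$ times in each variable $y_i$ with $i\in\mathcal A$. Up to sign, \eqref{eq:orthant} becomes
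$$\prod_{i\in\mathcal A}\frac1{\omega_i(\omega_i+1)\cdots(\omega_i+d-1)}\ \int_{(0,\infty)^{n+1}}\prod_{i\in\mathcal A}y_i^{\,\omega_i+d-1}\ \Big(\prod_{i\in\mathcal A}\partial_i^d\Big)\psi\,dy .$$
The last integral is holomorphic where all $\mathrm{Re}\,\omega_i>-d$. As $d$ is arbitrary, $\widehat T$ extends meromorphically to $\mathbb C$. Its poles have order at most $n+1$. They lie in $\frac1{q_0}\Z\cap(-\infty,-\nu_0]$, where $q_0$ is a common multiple of the non-zero $\mathbf a_i$ in all the charts, and $\nu_0$ does not depend on $B$. The same formula shows that in any vertical strip of finite width, at a fixed distance from this set,
$$|\widehat T(\zeta)|\le C\|B\|_{C^r}(1+|\zeta|)^{-2}$$
for some $r$.

By Mellin inversion, $T(\e)=\frac1{2\pi\ii}\int\e^{-\zeta}\,\widehat T(\zeta)\,d\zeta$ along a vertical line far to the right. Choose $R'>R$ such that $(R,R']$ does not meet $\frac1{q_0}\Z$, and move the line to $\mathrm{Re}\,\zeta=-R'$. The new integral is at most $C\|B\|_{C^r}\e^{R'}$. The residue at $\zeta=-\nu$ is $\e^\nu$ times a polynomial in $\log\e$ of degree at most $n$. By Cauchy's formula, its coefficients are bounded by $C\|B\|_{C^r}$.
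\end{proof}

\section{Generic H\"ormander systems}\label{app:generic}

The minors $\Delta_I$ are polynomials in $\e$ and in the $(s-1)$-jet of $X$. So we can resolve them on the jet space, and restrict the resolution to the jets of a transverse system.

\begin{proof}[Proof of Prop.~\ref{prop:mono} b)]
Give $M$ a compatible real-analytic structure. Let $X^0$ be a smooth H\"ormander system whose brackets of length at most $s$ span $TM$. It is enough to find an open set of monomializable systems with $X^0$ in its closure.

Let $\cJ$ be the analytic manifold of those $(s-1)$-jets of $k$-tuples of vector fields whose brackets of length at most $s$ span the tangent space at the base point. For $X$ near $X^0$, let $\Sigma_X\subset\cJ$ be the image of the jet of $X$. It is a submanifold, which we identify with $M$. Fix a relatively compact open neighbourhood $\cJ_0$ of $\Sigma_{X^0}$ in $\cJ$.

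The minors generate an analytic sheaf of ideals on $\cJ\times\R$, with zero set $\{\e=0\}$. As in the proof of Prop.~\ref{prop:mono} a), we obtain a proper analytic map $\Pi\colon\cW\to\cJ_0\times(-1,1)$ satisfying the analogues of i) and ii) of Def.~\ref{def:mono}. Let $\varpi\colon\cW\to\cJ_0$ be its first component.

For $d\ge1$ let $S_d\subset\cW$ be the set of points where $\{\e\circ\Pi=0\}$ has exactly $d$ local branches. Near such a point, number the coordinates so that those occurring in $y^{\mathbf a}$ are $y_1,\dots,y_d$. Then $S_d=\{y_1=\dots=y_d=0\}$, and no other coordinate occurs in $y^{\mathbf b}$. Call $X$ \emph{good} if $\Sigma_X\subset\cJ_0$ and $\varpi|_{S_d}$ is transverse to $\Sigma_X$ for all $d\ge1$.

\underline{Claim:} \emph{Good systems are monomializable.}

Over $\{\e\ne0\}$ the map $\varpi$ is a submersion. So $\varpi$ is transverse to $\Sigma_X$ everywhere, and $W:=\varpi^{-1}(\Sigma_X)$ is a closed submanifold of dimension $n+1$. The restriction $\pi\colon W\to\Sigma_X\times(-1,1)$ of $\Pi$ is proper and satisfies i). Moreover $W$ is transverse to each $S_d$. Hence $y_1,\dots,y_d$ restrict to part of a coordinate system on $W$, and ii) follows. \hfill$\bigtriangleup$

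\underline{Claim:} \emph{The set of good systems is open.}

Suppose that $X^{(j)}\to X$, where $X$ is good and transversality fails for $X^{(j)}$ at a point $\xi_j$. Since $\Pi$ is proper, we may assume that $\xi_j\to\xi$, with $\xi\in S_d$ for some $d\ge1$ and $\varpi(\xi)\in\Sigma_X$. In coordinates at $\xi$, the tangent space of the stratum through $\xi_j$ contains $\ker(dy_1,\dots,dy_d)$. At $\xi$, the image of this kernel under $d\varpi$ is transverse to $\Sigma_X$. So at $\xi_j$ it is transverse to $\Sigma_{X^{(j)}}$ for large $j$, a contradiction. \hfill$\bigtriangleup$

\underline{Claim:} \emph{$X^0$ is a limit of good systems.}

By compactness there is a finite-dimensional subspace $V\subset\vX(M)^k$ which surjects onto the $(s-1)$-jets at every point. For $v$ in a small ball $V_0\subset V$, the map $(x,v)\mapsto j_x^{s-1}(X^0+v)$ is a submersion $M\times V_0\to\cJ_0$. Its fibre product with $\varpi|_{S_d}$ is therefore a manifold. If $v$ is a regular value of the projection of this manifold to $V_0$, then $\varpi|_{S_d}$ is transverse to $\Sigma_{X^0+v}$. By Sard's theorem, $X^0+v$ is good for almost every $v\in V_0$.
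\end{proof}

\end{document}
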